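\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amsthm,amssymb,fullpage}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}[section]

\title{Uniform Fourier decay for hypersurface measures in $\R^4$ and the stability of oscillatory integrals in three variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Fourier transform of a smooth local measure on an arbitrary smooth hypersurface in $\R^4$ decays, uniformly in all directions, at every rate below its rate in the normal direction. For real analytic hypersurfaces the rate itself is attained up to a logarithmic factor. This was known in $\R^3$ and is false in $\R^5$. We also determine all phases in three variables whose oscillatory integral estimates are unstable under perturbation. They form an explicit family containing Varchenko's counterexample to Arnold's conjecture.
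\end{abstract}

\section{Background and theorem statements}

\subsection{Overview}

Let $S$ be the graph in $\R^4$ of a smooth real function $f$ defined near the origin of $\R^3$, with
\[ f(0)=0 \hskip 1in \nabla f(0)=0 \tag{1.1}\]
Given a small ball $D$ centered at the origin and $\phi\in C_c^\infty(D)$, let $\mu$ be the measure on $S$ with density $\phi$. Its Fourier transform is
\[ \hat\mu(\lambda)=\int e^{-i\lambda_1x_1-i\lambda_2x_2-i\lambda_3x_3-i\lambda_4f(x)}\phi(x)\,dx \tag{1.2}\]
Let $\beta=\beta(f)$ be the supremum of the $\tau$ such that, for some $D$, one has $\hat\mu(0,0,0,s)=O(|s|^{-\tau})$ for all $\phi\in C_c^\infty(D)$. Thus $-\beta$ is the oscillation index of $f$. We will show that $\beta$ governs the decay of $\hat\mu$ uniformly in all directions.

The proof compares the real and complex singularities of $f$. If they have the same integrability threshold, the semicontinuity theorem of Demailly and Koll\'ar [DK] gives estimates that survive every small perturbation of the phase. Our main step, Theorem 3.1, shows that in three variables the two thresholds can differ only if $f$ has a very special leading term. For those $f$, general perturbations do destroy the estimates. Theorem 4.1 shows that linear perturbations, which are the ones occurring in $(1.2)$, do not.

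Arnold [A] asked whether oscillatory integral estimates are stable under small perturbations of the phase. Karpushkin [K1][K2] proved that they are for real analytic phases in two variables. This settles the analogue of our problem in $\R^3$, and Ikromov and M\"uller [IM] extended that consequence to smooth surfaces of finite type. Greenblatt [G1] recently treated real analytic surfaces in $\R^3$ with singular weights, obtaining sharp estimates for exponents below $\frac13$.

In three variables Varchenko [V] showed that stability can fail, so Karpushkin's theorem does not extend. Phong, Stein and Sturm [PSS] proved that the integrability of $|f|^{-\tau}$ remains stable in three variables when $\tau<2/N$, where $N$ is the order of vanishing of $f$. For $(1.2)$ itself, sharp exponents were known for convex hypersurfaces of finite line type [BNW], and for real analytic hypersurfaces when the exponent is at most $\frac14$ [G2]. In 2026 Ikromov and Toshpulatov [IT] treated polynomial graphs in $\R^4$ whose Gaussian curvature vanishes identically. Our theorem places no condition on $S$ or on the exponent.

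\subsection{Motivation for the optimal decay rate for $|\hat\mu(\lambda)|$}

For a smooth function $F$ with $F(0)=0$, put
\[ \eta(F)=\sup\{\tau\geq0:\ |F|^{-\tau}\text{ is integrable near }0\} \tag{1.3}\]
As explained in [G1, Section 1.2], one expects the decay of $\hat\mu$ to reflect the largest mass that $\mu$ gives to a thin slab. The slabs about the tangent plane at the origin have exponent $\eta(f)$. The question is whether a slightly tilted slab can be heavier.

The following functions show why this is delicate. The function $|x|^{2L}$ on $\R^3$ has $\eta=\frac3{2L}$, but its perturbation $(|x|^2-t^2)^L$ vanishes to order $L$ on a sphere and has exponent $\frac1L$. A complex singularity without real points has become visible. It turns out that in three variables this is the only mechanism.

\begin{definition}
We say $f$ is of \emph{Varchenko type} if there are integers $j\geq1$ and $L\geq2$, linear coordinates $(X,z)\in\R^2\times\R$, and a polynomial map $\Gamma:\R\to\R^2$ of degree at most $j$ with $\Gamma(0)=0$, such that the following holds. Put $Y=X-\Gamma(z)$, give the components of $Y$ weight $j$, and give $z$ weight $1$. Then the part of lowest weight in the Taylor series of $f$ is
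\[ H=g^Lh,\hskip .5in g=|Y|^2+z^{2j} \tag{1.4}\]
where $h$ is a nonzero weighted homogeneous polynomial of weight $b<L$. We write $d=2jL+b$ for the weight of $H$.
\end{definition}

\subsection{Theorem statements}

Let $\kappa$ be the rank of the Hessian of $f$ at $0$. By the splitting lemma, in suitable coordinates $f$ is the sum of a nondegenerate quadratic form in $\kappa$ variables and a function $f_0$ of the other $3-\kappa$ variables, vanishing to order at least three. If $\kappa=0$ then $f_0=f$, and if $\kappa=3$ we set $\eta(f_0)=0$.

\begin{theorem}
Let $f$ be any smooth function satisfying $(1.1)$.
\begin{enumerate}
\item For each $\tau<\beta$ there is a ball $D$ such that for all $\phi\in C_c^\infty(D)$ and all $\lambda\in\R^4$,
\[ |\hat\mu(\lambda)|\leq C(1+|\lambda|)^{-\tau} \tag{1.5a}\]
\item If $f$ is real analytic, there is a ball $D$ such that for all $\phi\in C_c^\infty(D)$ and all $\lambda\in\R^4$,
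\[ |\hat\mu(\lambda)|\leq C(1+|\lambda|)^{-\beta}(\ln(2+|\lambda|))^2 \tag{1.5b}\]
\item One has $\beta=\frac\kappa2+\eta(f_0)$. If $D$ is small, $\phi\geq0$ and $\phi(0)>0$, then $(1.5a)$ fails for every $\tau>\beta$, even along the $\lambda_4$ axis.
\end{enumerate}
\end{theorem}

The constants depend on $f$ and $\phi$, and in $(1.5a)$ on $\tau$. The power $2$ in $(1.5b)$ is needed for $f=(x_1x_2x_3)^2$. We do not determine the best power of the logarithm for each individual $f$.

Call $f$ \emph{stable} if for each $\tau<\beta$ there are a ball $D$ and constants $M,\epsilon,C>0$ such that
\[ \Big|\int e^{is\Phi(x)}\phi(x)\,dx\Big|\leq C\|\phi\|_{C^M}(1+|s|)^{-\tau} \tag{1.6}\]
for all $\phi\in C_c^\infty(D)$ and all smooth real $\Phi$ with $\|\Phi-f\|_{C^M(D)}<\epsilon$. The next theorem answers Arnold's question in three variables, at the level of exponents.

\begin{theorem}
A smooth function $f$ satisfying $(1.1)$ is stable if and only if it is not of Varchenko type. If $f$ is of Varchenko type, then $\beta=\frac{2j+1}{d}$, and $(1.6)$ fails along a one-parameter polynomial deformation of $f$ whenever
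\[ \frac{2j+1+1/L}{d+1}<\tau<\frac{2j+1}{d} \tag{1.7}\]
\end{theorem}

The interval in $(1.7)$ is nonempty because $b<L$. Theorem 1.1 also gives the optimal $L^2$ smoothing for convolution with $\mu$.

\begin{corollary}
If $1<p<\infty$, $s<2\beta\min(\frac1p,1-\frac1p)$ and $D$ is small enough, then convolution with $\mu$ maps $L^p(\R^4)$ to $L^p_s(\R^4)$. If $D$ is small, $\phi\geq0$ and $\phi(0)>0$, this fails for $s>\beta$ and every $p$.
\end{corollary}

\subsection{Examples}

\noindent{\bf Example.} Varchenko's counterexample in [V] is a deformation of $(x_1^2+x_2^2+x_3^4)^2$ plus terms of high order. This is the case $j=L=2$, $h=1$ of Definition 1.1. The phase is unstable, but by Theorem 1.1 its graph has uniform Fourier decay with exponent $\frac58$. Likewise $((x_1-x_3^2)^2+(x_2-x_3^3)^2+x_3^6)^4$ is unstable, and its graph has uniform exponent $\frac7{24}$.

\medskip
\noindent{\bf An example in $\R^5$.} The failure of Theorem 1.1 in the next dimension is known; see the cubic phase discussed in [Gr]. Here is a simple variant of Varchenko's construction. For $(x,w)\in\R^3\times\R$ let $f=w^2+(|x|^2-w)^4$. Stationary phase in $w$ leaves the phase $|x|^8+O(|x|^{12})$, so the exponent in the normal direction is $\frac12+\frac38$. For any small $t>0$, however,
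\[ f-2tw+t^2=(w-t)^2+(|x|^2-w)^4\]
is less than $\delta$ on a set of measure at least $C_t\delta^{3/4}$. By Lemma 2.2 below, the exponent in the corresponding direction is at most $\frac34$.

\section{Van der Corput lemmas and sublevel set lemmas}

This section collects consequences of known results, in the forms we need.

\begin{lemma}
\begin{enumerate}
\item If $|u^{(m)}|\geq A$ on an interval, $m \geq 1$, then $|\{|u|<\delta\}|\leq C_m(\delta/A)^{1/m}$.
\item If $u$ is $C^2$ on a closed disk in $\R^2$ and the Hessian of $u$ or of $-u$ is at least $A$ times the identity, then $|\{|u|<\delta\}|\leq4\pi\delta/A$.
\end{enumerate}
\end{lemma}

Part 1 is standard [CaCW]. For part 2, assume $u$ is convex and use polar coordinates $(t,\theta)$ about its minimum point on the disk. Then $t\leq A^{-1}\partial_tu$, and the estimate follows by integration.

\begin{lemma} ([CaCW]; see [G1, Theorem 5.1])
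Let $\nu$ be a finite positive measure and $0<\tau<1$. If $|\int e^{isF}d\nu|\leq A|s|^{-\tau}$ for all $s\neq0$, then $\nu(\{|F-a|\leq\delta\})\leq C_\tau A\delta^\tau$ for all $a$ and $\delta$.
\end{lemma}

For a polynomial $P$ in $n$ variables, let $c_q(P)$ be the supremum of the $\tau$ for which $|P|^{-2\tau}$ is integrable near $q$ in $\C^n$. This is the log canonical threshold, and it is defined similarly for ideals. Let $\mathfrak m$ be the maximal ideal at $0$. We use the following results of [DK] (Theorem 0.2, (0.2.6), 1.4, 2.2 and 2.9 there).

\begin{itemize}
\item[(a)] If $\tau<c_0(P_0)$, the integral of $|P|^{-2\tau}$ over a fixed complex ball about $0$ is bounded for all $P$ close to $P_0$.
\item[(b)] Changing $P$ by an element of $\mathfrak m^{M+1}$, or passing to the ideal $(P)+\mathfrak m^{M+1}$, changes $c_0$ by at most $\frac n{M+1}$.
\item[(c)] $c_0(P)\geq1/\mathrm{ord}_0P$, and restriction to a linear subspace does not increase $c_0$.
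\end{itemize}

By (b), for a smooth $F$ we may define $c_q(F)$ as the limit of the thresholds of its Taylor polynomials at $q$. By (a) and scaling, $c_q(F)$ is at least the threshold of the lowest order homogeneous part of $F$. One blowup shows that a binary form of degree $m$ whose linear factors have multiplicity at most $b$ has threshold at least $\min(\frac2m,\frac1b)$.

Below, ``subanalytic'' means globally subanalytic; see [DMi] for the basic properties. A positive subanalytic function of $\delta$ is comparable to a rational power of $\delta$ as $\delta\to0$. In a subanalytic family of such functions only finitely many powers occur [Mi, Proposition 5.2]. Volumes need not be subanalytic, so we use a substitute.

\begin{lemma}
Let $S_t\subset[-1,1]^n$ be a subanalytic family of sets. There is a subanalytic function $W(t)$ such that for all $0<\delta<\frac12$,
\[ W(t)\leq|S_t|\leq C\big(W(t)|\ln\delta|^{n-1}+\delta\big) \tag{2.1}\]
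\end{lemma}

\noindent{\bf Proof.} For $S\subset[-1,1]^m$, let $S(h)\subset[-1,1]^{m-1}$ be the set of points over which the fiber of $S$ has length at least $h$. The length of a subanalytic subset of the line is a subanalytic function of the parameters. Also
\[ h|S(h)|\leq|S|\leq2^m\delta+\sum_{h\in[\delta/2,\,2]\text{ dyadic}}2h|S(h)|\]
Iterating this proves $(2.1)$ with $W(t)=\sup h_1\cdots h_{n-1}|S_t(h_1)\cdots(h_{n-1})|$, the supremum being over $0<h_i\leq2$. \qed

\begin{lemma}
Let $F$ be smooth near a compact set $K\subset\R^n$, and suppose $0<\tau<c_q(F)$ for all $q\in K$. There are a neighborhood $U$ of $K$ and constants $M,\epsilon,C$ such that $|\{x\in U:|\Phi(x)|<\delta\}|\leq C\delta^\tau$ whenever $\|\Phi-F\|_{C^M(U)}<\epsilon$ and $\delta>0$.
\end{lemma}

\noindent{\bf Proof.} We may assume $K=\{0\}$ and $F(0)=0$, so that $c_0(F)\leq1$. Choose $M$ and $\tau_1$ with $\tau+\frac n{M+1}<\tau_1<c_0(F_M)$, where $F_M$ is the Taylor polynomial of degree $M$. Take a small closed real ball $B$ about $0$, and a small closed ball $T$ about $F_M$ in the space of real polynomials of degree at most $M$, both well inside the sets given by (a) for the exponent $\tau_1$.

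Let $W(P,\delta)$ be the function of Lemma 2.3 for the sets $\{x\in B:|P|<\delta\}$. Suppose $\sup_{P\in T}W(P,\delta)$ is comparable to $\delta^e$ with $e<\tau_1$. By definable choice and Puiseux's theorem, there are an integer $k$ and an analytic arc $s\mapsto P_s\in T$, $0 \leq s < s_0$, with $W(P_s,s^k)\geq C^{-1}s^{ke}$. By (a), for each $\sigma>0$ the function $|P_s(x)|^{-2\tau_1}|s|^{2\sigma-2}$ is integrable on a complex neighborhood of $B\times\{0\}$.

It follows that $|P_s(x)|^{-\tau_1}|s|^{\sigma-1}$ is integrable on a real neighborhood. Indeed, near a real point of a resolution of singularities of $sP_s(x)$, the two integrands, including Jacobians, are comparable to $\prod|u_i|^{2a_i}$ and $\prod|u_i|^{a_i}$. Each is integrable exactly when all $a_i>-1$. But the real integral is at least $C^{-1}\int_0^{s_1} s^{k(e-\tau_1)+\sigma-1}ds$ for some $s_1>0$, and this diverges for small $\sigma$. This contradiction and $(2.1)$ give
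\[ |\{x\in B:|P(x)|<\delta\}|\leq C\delta^{\tau+\frac n{M+1}}\hskip .4in (P\in T) \tag{2.2}\]

If $U\subset B$ is a small ball and $\Phi$ is close to $F$ in $C^{M+1}(U)$, then the degree $M$ Taylor polynomial of $\Phi$ at any point of $U$ belongs to $T$. Cover $U$ by $O(\delta^{-n/(M+1)})$ cubes of side $\delta^{1/(M+1)}$. On each cube $\Phi$ is within $C\delta$ of such a polynomial. Apply $(2.2)$ and add over the cubes. \qed

\medskip
The next lemma is the stationary set method of [BaGuZhZo], with its proof recalled.

\begin{lemma}
\begin{enumerate}
\item Let $\Phi_t$ be a subanalytic family of bounded functions on cubes $Q_t\subset\R^n$. For $\psi\in C_c^\infty(Q_t)$, with $C$ depending only on the family,
\[ \Big|\int e^{is\Phi_t}\psi\Big|\leq C\|\partial_1\cdots\partial_n\psi\|_{L^1}\sup_a|\{x\in Q_t:|\Phi_t-a|\leq\pi/|s|\}| \tag{2.3}\]
\item Let $0<\tau'<\tau$. There is an $M$ with the following property. Suppose that on a ball $B$ one has $\|\Phi\|_{C^M}\leq A$ and $|\{|\Phi-a|<\delta\}|\leq A\delta^\tau$ for all $a,\delta$. Then $|\int e^{is\Phi}\psi|\leq C_{A,B}\|\psi\|_{C^n}(1+|s|)^{-\tau'}$ for $\psi$ supported in $\frac12B$.
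\end{enumerate}
\end{lemma}

\noindent{\bf Proof.} Take $s>0$. The fundamental theorem of calculus reduces part 1 to the integral of $e^{is\Phi_t}$ over a box $R\subset Q_t$. Put $V(a)=|\{x\in R:a\leq\Phi_t<a+\pi/s\}|$. By Fubini's theorem,
\[ \int_Re^{is\Phi_t}dx=\frac{is}2\int e^{isa}V(a)\,da\]
By [CLR], $V$ is definable in the o-minimal structure $\R_{\rm an,exp}$, jointly with all its parameters. So it has boundedly many intervals of monotonicity, and integration by parts gives $(2.3)$.

For part 2, let $s$ be large and use a partition of unity on cubes of side $s^{-1/M}$. On each cube replace $\Phi$ by its Taylor polynomial $P$ of degree $M-1$, and absorb $e^{is(\Phi-P)}$ into the amplitude. The new amplitude satisfies $\|\partial_1\cdots\partial_n(\cdot)\|_{L^1}\leq C\|\psi\|_{C^n}$, and $|\Phi-P|\leq C/s$. Part 1, for the family of all such polynomials, bounds the sum by $C\|\psi\|_{C^n}s^{n/M-\tau}$. \qed

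\begin{corollary}
Suppose $F(0)=0$ and $0<\tau<c_0(F)$. Then on some ball about $0$, and for all $\Phi$ in some $C^M$ neighborhood of $F$, one has $\sup_a|\{|\Phi-a|<\delta\}|\leq C\delta^\tau$ and the estimate $(1.6)$.
\end{corollary}

To see this, apply Lemma 2.4 to $\Phi-a$ for small $a$, with a slightly larger exponent. After the ball is shrunk, the other values of $a$ give empty sets for small $\delta$. Then use Lemma 2.5.

\section{Resolution of singularities and real thresholds in three dimensions}

\begin{theorem}
Let $F$ be a smooth real function near $0\in\R^n$ with $F(0)=0$ and $c_0(F)<\eta(F)$. Then $n\geq3$. If $n=3$ and $F$ vanishes to order at least three, then $F$ is of Varchenko type.
\end{theorem}

For $n\leq2$ this is known through adapted coordinates [V][PSS][Co], and [Sa] discusses the two thresholds in general. The case $n=1$ is trivial, so let $n\geq2$. Fix a rational $\tau$ with $c_0(F)<\tau<\eta(F)$.

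We work with varieties over $\R$, and call an irreducible variety \emph{real} if its real points are Zariski dense. Let $E$ be a prime divisor on a smooth birational model of affine $n$-space, lying over the origin. Write $v_E$ for the order of vanishing along $E$, and $A_E$ for one plus the order of the Jacobian. The number $v_E(F)$ is defined using the Taylor series. Integrating $|F|^{-\tau}$ near a general real point of $E$ shows that
\[ \tau v_E(F)<A_E\hskip .4in\text{whenever $E$ is real} \tag{3.1}\]

The following lemma uses the standard tie-breaking argument of birational geometry.

\begin{lemma}
There is a geometrically irreducible divisor $E$ over the origin, defined over $\R$, with $A_E<\tau v_E(F)$.
\end{lemma}

\noindent{\bf Proof.} By (b), for large $M$ the ideal $\mathfrak a=(F_M)+\mathfrak m^{M+1}$ has threshold less than $\tau$. Take a log resolution $\pi$ of $\mathfrak a$ over $\R$, by blowups over the origin. Let $E_i$ be its exceptional divisors, which are smooth and irreducible over $\R$. Put $a_i=v_{E_i}(\mathfrak a)\leq v_{E_i}(F)$ and $A_i=A_{E_i}$. Then $\min A_i/a_i<\tau$.

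The divisor $-\sum a_iE_i$ is $\pi$-nef, and there are positive rationals $b_i$ with $-\sum b_iE_i$ $\pi$-ample. Taking the $b_i$ small and generic, we can arrange that $t=\min A_i/(a_i+b_i)$ is attained at exactly one index $i_0$, and that $A_{i_0}<\tau a_{i_0}$. Put
\[ \Delta=\sum\big(t(a_i+b_i)-A_i+1\big)E_i\]
Then $-(K+\Delta)$ is $\pi$-ample, where $K$ is the canonical divisor, and $\pi_*\Delta=0$. In this situation the connectedness theorem [KM, Theorem 5.48] says that over $\C$ the union of the components of $\Delta$ with coefficient at least $1$ is connected near each fiber of $\pi$. This union is $E_{i_0}$. Being smooth and connected over $\C$, it is geometrically irreducible. \qed

\medskip
\noindent{\bf Proof of Theorem 3.1.} Let $E$ be as in Lemma 3.2. Starting from $Z_0=\{0\}$, blow up the center $Z_i$ of $v_E$. Call the new exceptional divisor $E_{i+1}$ and the new center $Z_{i+1}\subset E_{i+1}$. We work near the generic point of each center, where it is smooth. After finitely many steps the center is the divisor $E$ itself [KM, Lemma 2.45]. Each $Z_i$ is geometrically irreducible, because its function field is a subfield of that of $E$. In particular, a center that is a point is a real point.

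If $Z_i$ is real, so is the projective bundle $E_{i+1}$. By $(3.1)$, $E$ is not real. Hence there is a first $k\geq1$ for which $Z_k$ is not real. It is neither a point nor all of $E_k$. This proves that $n\geq3$. From now on $n=3$, so $Z_k$ is a curve.

Replace $F$ by a Taylor polynomial of high degree. This preserves the inequality $A_E<\tau v_E(F)$, as well as the orders and leading terms of $F$ along $E_1,\dots,E_k$. Let $F_i$ be the strict transform of $F$ after $i$ blowups, and $m_i$ its multiplicity along $Z_i$. We also write $E_i$ for its later strict transforms. Put $e_i=1-A_{E_i}+\tau v_{E_i}(F)$. By $(3.1)$ and the blowup formula,
\[ e_{i+1}=\tau m_i-(\mathrm{codim}\,Z_i-1)+\sum_{l:\,Z_i\subset E_l}e_l\ <\ 1\hskip .4in(0\leq i<k) \tag{3.2}\]

\medskip
\noindent{\bf Step 1. The curve $Z_k$ has high multiplicity.}

An earlier exceptional divisor containing $Z_{k-1}$ meets $E_k$ in a real line or in a section over $Z_{k-1}$. These curves are real, so $E_k$ is the only exceptional divisor containing $Z_k$. Let $L$ be the multiplicity of $Z_k$ in the zero divisor of $F_k|_{E_k}$.

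Since $A_E<\tau v_E(F)$ and $e_k<1$, the pair with boundary $E_k+\tau'\,\mathrm{div}F_k$ is not log canonical at the generic point of $Z_k$, for $\tau'$ slightly less than $\tau$. By inversion of adjunction [KM, Theorem 5.50], the restriction of $\tau'\,\mathrm{div}F_k$ to $E_k$ has coefficient at least $1$ along $Z_k$. Thus
\[ \tau L>1 \tag{3.3}\]

\medskip
\noindent{\bf Step 2. The centers $Z_0,\dots,Z_{k-1}$ are points, and $Z_k$ is a conic.}

On the generic fiber of $E_{i+1}\to Z_i$, the function $F_{i+1}$ is given by a form of degree $m_i$. Hence $m_{i+1}\leq m_i$. In the generic fiber of $E_k\to Z_{k-1}$ the curve $Z_k$ has degree at least $2$, since otherwise it would be a real line or be birational to $Z_{k-1}$. Therefore $m_i\geq2L$, and so $\tau m_i>2$, for all $i<k$.

By $(3.2)$ and induction, all $e_i$ with $i\leq k$ are positive. If some $Z_i$ with $i<k$ were a curve, $(3.2)$ would give $e_{i+1}>1$. So these centers are points, and $(3.2)$ gives $\tau m_i<3$. Thus
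\[ 2L\leq m_{k-1}\leq\dots\leq m_0<3/\tau<3L \tag{3.4}\]
It follows that $Z_k$ is a conic in the plane $E_k$. It is geometrically irreducible and not real, so it is defined by a positive definite quadratic form $Q$. The lowest order part of $F_{k-1}$ at $Z_{k-1}$ is therefore
\[ T=Q^Lh_0,\hskip .4in\deg h_0=m_{k-1}-2L<L \tag{3.5}\]
Put $u=v_{E_k}$, and let $\nu_l$ be the value of $u$ on the maximal ideal of $Z_l$. Then $u(F)=\sum\nu_lm_l$ and $A_{E_k}=1+2\sum\nu_l$. So the inequality $e_k<1$ reads
\[ \sum_{l=0}^{k-1}\nu_l(\tau m_l-2)<1 \tag{3.6}\]

\medskip
\noindent{\bf Step 3. No $Z_l$ lies on $E_i$ with $i<l<k$.}

Suppose otherwise, and take $i$ as large as possible. Discard the first $i-1$ blowups and renumber, so that $i=1$ and $F$ is replaced by its strict transform. Both $(3.4)$ and $(3.6)$ remain true, the latter because its terms are positive. Now $Z_1,\dots,Z_\nu$ are the centers on $E_1$, for some $\nu\geq2$, and for $l\geq2$ the only center among $Z_1,\dots,Z_{k-1}$ on $E_l$ is $Z_l$. We have $\nu_{k-1}=1$, and each earlier $\nu_l$ is the sum of the $\nu_{l'}$ with $Z_{l'}\in E_{l+1}$. Hence $\nu_0=\nu$, and $\nu_l=1$ for $l\geq1$.

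We will project the sequence of blowups to a plane. The point $Z_2$ determines a line through $Z_1$ in the plane $E_1$. Choose real coordinates $(x_0,y_0,z_0)$ at $Z_0$ so that the direction of the $x_0$ axis lies neither on this line nor on the tangent cone of $F$. By Weierstrass preparation, $F$ is a unit times a polynomial $P_0$ in $x_0$ of degree $N=m_0$, with coefficients analytic in $(y_0,z_0)$.

Suppose coordinates $(x_l,y_l,z_l)$ at $Z_l$ have been chosen and $Z_{l+1}$ is not the direction of the $x_l$ axis. Then there are coordinates at $Z_{l+1}$ with
\[ x_l=\varepsilon_l\,(x_{l+1}+\text{const}) \tag{3.7}\]
Here $(y_{l+1},z_{l+1})$ are coordinates at a real point $Z'_{l+1}$ of the blowup of the $(y_l,z_l)$ plane, and $\varepsilon_l(y_{l+1},z_{l+1})$ is an equation of its exceptional curve. The $x_{l+1}$ axis lies in $E_{l+1}$. So $Z_{l+2}$ can be the direction of this axis only if $Z_{l+2}\in E_{l+1}$. This does not happen for $l\geq1$, and for $l=0$ our choice of coordinates excludes that direction. Thus $(3.7)$ holds at every step up to $Z_{k-1}$.

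The strict transforms $P_l$ are polynomials of degree at most $N$ in $x_l$, and $P_l=\varepsilon_l^{m_l}P_{l+1}$. Regard them as binary forms of degree $N$. Let $I$ be an $SL_2$-invariant of such forms, homogeneous of degree $a>0$. The substitution $x\mapsto\varepsilon x+\text{const}$ multiplies $I$ by $\varepsilon^{aN/2}$. So the functions $G_l=I(P_l)$ of $(y_l,z_l)$ satisfy
\[ G_l=\varepsilon_l^{\,a(m_l-N/2)}G_{l+1} \tag{3.8}\]

Drop the subscripts on the coordinates at $Z_{k-1}$. For generic $(y,z)$, the form $T(\cdot,y,z)$ has two roots of multiplicity $L$. Its other roots, including the one at infinity, have total multiplicity $N-2L<L$. So no root has multiplicity greater than $N/2$. By Hilbert's description of the null forms [MFK, Chapter 4, \S1], we can choose $I$ so that $I(T)$ is not identically zero. By scaling, $I(T)$ is then the lowest order part of $G_{k-1}$, and it has degree $a(m_{k-1}-N/2)$. Since $u(\varepsilon_l)=\nu_l$, equation $(3.8)$ gives
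\[ u(G_0)=a\sum_{l=0}^{k-1}\nu_l\,(m_l-N/2) \tag{3.9}\]

We now bound $u(G_0)$ from below. Up to a constant, $Q=(x-\ell(y,z))^2-\Theta(y,z)$, where $\ell$ is linear and $\Theta$ is a negative definite binary quadratic form. The substitution $x=\ell+\Theta^{1/2}x'$ turns $T$ into $\Theta^L$ times a polynomial in $x'$ with locally bounded coefficients. Hence
\[ |I(T)|\leq C|\Theta|^{a(L-N/4)}\]
for bounded complex $(y,z)$. So each of the two nonreal linear factors of $\Theta$ divides $I(T)$ to order at least $a(L-N/4)$.

Let $\mu_l$ be the multiplicity at $Z_l'$ of the strict transform of the plane curve $G_0=0$. The function $G_{k-1}$ is this strict transform multiplied by a unit and by equations of exceptional curves. Those curves have real tangents. Therefore
\[ \mu_{k-1}\geq\mu_*:=a(2L-N/2)\]
Multiplicities do not increase under blowups, so $\mu_l\geq\mu_*$ for all $l$. The points $Z_1',\dots,Z'_\nu$ lie on the first exceptional curve, so the proximity inequality for plane curves gives $\mu_0\geq\mu_1+\dots+\mu_\nu\geq\nu\mu_*$. Consequently
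\[ u(G_0)=\sum_l\nu_l\mu_l\geq\mu_*\Big(\sum_l\nu_l+\nu^2-\nu\Big) \tag{3.10}\]
Comparing $(3.9)$ and $(3.10)$, and using $\nu\geq2$, we get
\[ \sum_l\nu_l(m_l-2L)\geq(\nu^2-\nu)(2L-N/2)\geq4L-N\]
Multiply by $\tau$. Since $\tau L>1$ and $\tau N<3$, we obtain $\sum\nu_l(\tau m_l-2)>1$. This contradicts $(3.6)$ and completes Step 3.

\medskip
\noindent{\bf Step 4. The leading term.}

Return to the original numbering and put $j=k$. Choose linear coordinates $(X,z)$ so that, if $j\geq2$, the point $Z_1$ is the direction of the $z$ axis. By Step 3 and induction, there is a polynomial $\Gamma$ of degree at most $j-1$ with $\Gamma(0)=0$ such that $(Y/z^{j-1},z)$ are coordinates at $Z_{j-1}$, where $Y=X-\Gamma(z)$. Thus $u$ is the weighted order for the weights of Definition 1.1, and $A_{E_j}=2j+1$.

By $(3.5)$, the part $H$ of lowest weight in $F$ is a power of $z$ times $T(Y/z^{j-1},z)$. Put $g=Q(Y,z^j)$, which is prime to $z$. Then $g^L$ divides the polynomial $H$; write $H=g^Lh$. The weight $d$ of $H$ satisfies $\tau d<2j+1$ by $(3.1)$. Together with $(3.3)$ this gives $d<(2j+1)L$, so $h$ has weight less than $L$.

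Completing the square in $Q$ brings $g$ to the form $|Y|^2+z^{2j}$. This requires only a linear change in $X$, a rescaling of $z$, and the addition of a multiple of $z^j$ to $\Gamma$. Finally, if $L=1$ then $h$ is constant and $F$ vanishes to order at most two. Hence $L\geq2$, and the proof of Theorem 3.1 is complete. \qed

\section{A key estimate}

\begin{theorem}
Suppose $f$ is of Varchenko type and $0<\tau<\frac{2j+1}d$. There are a neighborhood $U$ of $0$ and a constant $C$ such that for every affine function $\ell$ on $\R^3$ and every $\delta>0$,
\[ |\{x\in U:|f(x)-\ell(x)|<\delta\}|\leq C\delta^\tau \tag{4.1}\]
\end{theorem}

\noindent{\bf Proof.} Since $L\geq2$ and $b<L$, we have $\tau<\frac34$ and $b\tau<1$. The change of variables from $(X,z)$ to $(Y,z)$ preserves measure. For $r>0$ put $f_r(Y,z)=r^{-d}f(r^jY,rz)$, and define $\ell_r$ in the same way. Then $f_r\to H$ in $C^\infty$ on compact sets as $r\to0$, and
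\[ \ell_r=\omega\cdot Y+p(z),\hskip .4in p(z)=r^{-j}\omega\cdot\Gamma(rz)+a_1z+a_0 \tag{4.2}\]
Here $\omega\in\R^2$ and $a_0,a_1\in\R$ are arbitrary, and $\deg p\leq j$. Let $K=\{1\leq g\leq4^j\}$. It suffices to prove that for all small $r$, uniformly in $\ell$,
\[ |\{(Y,z)\in K:|f_r-\ell_r|<\delta\}|\leq C\delta^\tau \tag{4.3}\]
Indeed, adding over dyadic $r$ then bounds the left side of $(4.1)$ by $C\sum_rr^{2j+1}(r^{-d}\delta)^\tau\leq C'\delta^\tau$. We may assume $\delta\leq1$ in $(4.3)$.

If $b=0$, or if $b=1$ and $j\geq2$, then $h$ is a multiple of $z^b$. If $b=j=1$, then $(Y,z)$ are linear coordinates, and a rotation makes $h$ a multiple of $z$. So the following two cases cover all possibilities.

\medskip
\noindent{\bf Case 1.} $b\geq2$, and either $j=1$ or $h$ is not a multiple of $z^b$.

We claim that at each $q=(Y_0,z_0)\in K$ there is a derivative $\partial^\alpha$ with
\[ 2\leq|\alpha|\leq b,\hskip .3in\partial^\alpha H(q)\neq0,\hskip .3in\partial^\alpha\ell_r\equiv0\ \text{ for all }\ell \tag{4.4}\]
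Suppose first that $j=1$, so that $\ell_r$ is affine. If $\nabla H(q)\neq0$, Euler's identity shows that the Hessian of $H$ at $q$ is nonzero. If $\nabla H(q)=0$, then $H(q)=0$, and $H$ vanishes at $q$ to the same order as $h$. That order lies between $2$ and $b$.

Now let $j\geq2$. A derivative of order at least two that involves $Y$ annihilates $\ell_r$. So it is enough to show that $\nabla_YH-\nabla_YH(q)$ vanishes at $q$ to order at most $b-1$. If $\nabla_YH(q)\neq0$, the order is $1$ by Euler's identity. Assume then that $\nabla_YH(q)=0$.

Suppose $z_0\neq0$. Let $e$ be the degree of $h$ in $Y$, so that $1\leq e\leq b/j$. We have
\[ \nabla_YH=g^{L-1}(g\nabla_Yh+2LhY)\]
On the plane $z=z_0$ the factor in parentheses is a nonzero polynomial of degree at most $e+1$. If $e\geq2$, then $b\geq4$ and $e+1\leq\frac b2+1\leq b-1$. If $e=1$, then $h(q)\neq0$, for otherwise $\nabla_YH(q)=g^L\nabla_Yh\neq0$. Along the line through $q$ in this plane on which $h$ is constant, the second derivative of $H$ is then nonzero, since $g^L$ has positive definite Hessian in $Y$. So the order is $1$.

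Suppose $z_0=0$. The ordinary degree of $h$ is at most $b$, and its part of ordinary degree $b$ is a multiple of $z^b$. If $h$ vanished to order $b$ at $q$, it would be a translate of that part in the $Y$ variable, and hence a multiple of $z^b$. So $h$ and $H$ vanish at $q$ to order at most $b-1$. Write $H=\sum z^iH_i(Y)$. Then
\[ jY\cdot\nabla_YH=\sum(d-i)z^iH_i(Y)\]
Since $b<d$, this has the same order at $q$ as $H$. Thus $\nabla_YH$ vanishes to order at most $b-1$, and $(4.4)$ is proved.

Put $m=|\alpha|$, and write $\partial^\alpha=\sum t_i\partial_{v_i}^m$ as a combination of powers of directional derivatives. Each $p_i=\partial_{v_i}^m\ell_r$ is a polynomial in $z$ of degree at most $j$, and $\sum t_ip_i=0$. Hence there is an $\epsilon_0>0$, independent of $\ell$ and $r$, such that for every $z$ some index $i$ satisfies
\[ |\partial_{v_i}^mH(q)-p_i(z)|\geq2\epsilon_0\]
For each $i$ this condition defines boundedly many intervals in $z$. On a small ball about $q$, and for small $r$, it implies $|\partial_{v_i}^m(f_r-\ell_r)|\geq\epsilon_0$. Apply Lemma 2.1 on the lines in the direction $v_i$. The sublevel set in this ball has measure at most $C\delta^{1/m}\leq C\delta^\tau$. Compactness of $K$ now gives $(4.3)$.

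\medskip
\noindent{\bf Case 2.} $h$ is a multiple of $z^b$.

We may take $h=z^b$. Consider a Taylor monomial $Y^\gamma z^i$ of $f$ with $i<b$. Its weight exceeds $d$, so $|\gamma|\geq2L+1$, and the excess is at least $\max(1,j-b+i)$. Taylor's theorem in $z$ therefore gives
\[ f_r=z^b\big(g^L+rR_b(Y,z)\big)+\sum_{i<b}r^{\max(1,\,j-b+i)}z^iR_i(Y) \tag{4.5}\]
The functions $R_i$ depend on $r$, but all their derivatives are bounded uniformly in $r$ on compact sets. Let $\rho=r^{\max(1,j-b)/b}$ if $b\geq1$, and $\rho=0$ if $b=0$. Each power of $r$ in the sum in $(4.5)$ is at most $\rho^b\leq\rho^{b-i}$.

Where $|z|\geq C_0\rho$, the Hessian of $f_r-\ell_r$ in $Y$ equals
\[ z^b\big(\nabla_Y^2(g^L)+O(r)+O(C_0^{-1})\big)\]
For large $C_0$ and small $r$, the matrix in parentheses is uniformly positive definite near $K$. Cover $K$ by finitely many products of a small disk and a small interval, and apply part 2 of Lemma 2.1 for each fixed $z$. This region contributes at most
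\[ C\int_{|z|\leq2}\min(1,\delta|z|^{-b})\,dz\leq C\delta^\tau\int_{|z|\leq2}|z|^{-b\tau}dz\leq C'\delta^\tau\]

It remains to treat $b\geq1$ and $|z|\leq C_0\rho$. Put $z=\rho t$. Then $(Y,t)$ lies in the fixed set $K'=\{\frac12\leq|Y|\leq2^j,\ |t|\leq C_0\}$. By $(4.2)$ and $(4.5)$,
\[ \Psi:=\rho^{-b}(f_r-\ell_r)=t^b|Y|^{2L}+\sum_{i<b}t^iB_i(Y)-\tilde\omega\cdot Y-\tilde p(t)+o(1) \tag{4.6}\]
Here the $B_i$ are bounded in $C^\infty$, the error tends to $0$ in $C^\infty$ as $r\to0$ and does not depend on $\ell$, and
\[ \tilde p(t)=r^{-j}\tilde\omega\cdot\Gamma(r\rho t)+\tilde a_1t+\tilde a_0\]
The relation between $\tilde p$ and $\tilde\omega$ is essential. If $b<e\leq j$, the coefficient of $t^e$ in $\tilde p$ is at most
\[ C|\tilde\omega|r^{e-j}\rho^e=C|\tilde\omega|r^{j(e-b)/b} \tag{4.7}\]

We will show that $|\{(Y,t)\in K':|\Psi|<\delta\}|\leq C\delta^\tau$ for small $r$, uniformly in $\ell$. The remaining region then contributes at most $C\rho(\rho^{-b}\delta)^\tau\leq C\delta^\tau$ to $(4.3)$, as required.

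If this bound fails, there is a sequence of triples $(r,\ell,\delta)$, with $r\to0$ and $\delta\to0$, along which the measure divided by $\delta^\tau$ tends to infinity. We pass to subsequences freely.

If $|\tilde\omega|\to\infty$, the derivative of $\Psi$ in the direction of $\tilde\omega$ is large on $K'$, and Lemma 2.1 gives the bound $C\delta$. So $\tilde\omega$ is bounded, and by $(4.7)$ the coefficients of $\tilde p$ of degree greater than $b$ tend to $0$.

If the coefficients of degrees $1,\dots,b$ are unbounded, then $\max_{1\leq e\leq b}|\tilde p^{(e)}(t)|\to\infty$ uniformly for $|t|\leq C_0$. The $t$ interval then splits into boundedly many pieces, on each of which $|\partial_t^e\Psi|\geq1$ for some $1\leq e\leq b$. Lemma 2.1 gives the bound $C\delta^{1/b}$. If only the constant coefficient is unbounded, the sublevel set is eventually empty.

Thus all the coefficients are bounded, and we may assume that $\Psi$ converges in $C^\infty$ near $K'$ to a function
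\[ \Psi_0=t^b(|Y|^{2L}-a)+\sum_{i<b}t^i\bar B_i(Y)\]
with $a\in\R$. We claim that $c_q(\Psi_0)\geq\frac1b$ for every $q\in K'$. This is clear from (c) unless $\Psi_0$ vanishes at $q$ to order at least $b+1$. In that case restrict $\Psi_0$ to the plane through $q$ spanned by the $t$ direction and the radial direction in $Y$. Let $(s,t')$ be the corresponding coordinates centered at $q$, with $s$ radial. We have $\partial_t^{b+1}\Psi_0=0$ and $\partial_s\partial_t^b\Psi_0(q)\neq0$. So the lowest order part of the restriction is a binary form of degree $b+1$ in $(s,t')$ having $s$ as a simple factor. All its linear factors have multiplicity at most $b$, and its threshold is at least $\min(\frac2{b+1},\frac1b)=\frac1b$. This proves the claim.

Since $\tau<\frac1b$, Lemma 2.4 gives the bound $C\delta^\tau$ along the sequence. This contradiction completes Case 2 and the proof of Theorem 4.1. \qed

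\medskip
If $f$ is of Varchenko type, then $|f|\leq Cr^d$ on the set $\{g\leq r^{2j}\}$, whose measure is comparable to $r^{2j+1}$. Together with Theorem 4.1 for $\ell=0$, this shows that
\[ \eta(f)=\frac{2j+1}d \tag{4.8}\]

\section{The proof of Theorem 1.1}

Write $\eta=\eta(f_0)$. We prove parts 1 and 2 with $\frac\kappa2+\eta$ in place of $\beta$, and then show that no larger exponent is possible. This will also identify $\beta$.

Given $\epsilon>0$, we can take $D$ so small that $|\nabla f|\leq\epsilon/2$ on $D$. Integration by parts then shows that $\hat\mu$ decreases rapidly where $|(\lambda_1,\lambda_2,\lambda_3)|\geq\epsilon|\lambda_4|$. So it suffices to estimate $\int e^{is\Phi}\phi$ for $\Phi=f-\omega\cdot x$ with $|\omega|\leq\epsilon$, and $|s|\geq2$.

\medskip
\noindent{\bf Part 1.} Suppose first that $\kappa=0$, and let $0<\tau<\eta$. If $f$ is not of Varchenko type, then $c_0(f)\geq\eta$ by Theorem 3.1, and Corollary 2.6 applies. If $f$ is of Varchenko type, then Theorem 4.1 applies, by $(4.8)$. In either case there are a ball $B$ and an $\epsilon>0$ such that
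\[ |\{x\in B:|f(x)-\omega\cdot x-a|<\delta\}|\leq C\delta^\tau\hskip .4in(|\omega|\leq\epsilon,\ a\in\R) \tag{5.1}\]
Part 2 of Lemma 2.5 now gives $(1.5a)$ for all exponents below $\eta$.

Suppose $\kappa\geq1$. Choose linear coordinates $x=(x',x'')$ so that the Hessian of $f$ in $x''\in\R^\kappa$ is nondegenerate at $0$. Every $\Phi$ close to $f$ has a unique critical point in $x''$ near $0$, for each small $x'$. Let $\Phi_0(x')$ be the critical value. For $\Phi=f$ this is $f_0$, up to a change of coordinates. The map $\Phi\mapsto\Phi_0$ is continuous in the $C^\infty$ topology. Stationary phase with parameters [H, Section 7.7] gives
\[ \int e^{is\Phi}\phi\,dx=|s|^{-\kappa/2}\int e^{is\Phi_0(x')}\psi_s(x')\,dx' \tag{5.2}\]
The amplitude $\psi_s$ is supported in the projection of the support of $\phi$. Its $C^3$ norm is at most $C\|\phi\|_{C^M}$, uniformly in $s$ and for $\Phi$ in a $C^M$ neighborhood of $f$, if $M$ is large.

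If $\eta=0$, this already proves $(1.6)$ with exponent $\frac\kappa2$. Otherwise $f_0$ is a function of one or two variables, so $c_0(f_0)\geq\eta$ by Theorem 3.1. Corollary 2.6 applied to $\Phi_0$ proves $(1.6)$, and hence $(1.5a)$, for all exponents below $\frac\kappa2+\eta$.

\medskip
\noindent{\bf Part 2.} Let $f$ be real analytic. By $(5.2)$ we may assume $\eta>0$. Let $F_\omega(x')$ be the function $\Phi_0$ for $\Phi=f-\omega\cdot x$; when $\kappa=0$ it is $\Phi$ itself. It is analytic in $(x',\omega)$. Let $W$ be the function of Lemma 2.3 for the sets
\[ \{x':|x'|\leq\rho,\ |F_\omega(x')-a|<\delta\}\]
and let $W^*(\rho,\delta)$ be its supremum over $|\omega|\leq\rho$ and $a\in\R$. For each small $\rho$, this subanalytic function is comparable to $\delta^{e(\rho)}$ as $\delta\to0$, and $e(\rho)$ takes only finitely many values.

By the sublevel set estimates of Part 1, for each $\tau<\eta$ there is a $\rho$ with $e(\rho)\geq\tau$. Hence $e(\rho)\geq\eta$ for some $\rho$. Since $f_0$ vanishes to order at least three in at most three variables, $\eta\leq1$. So for this $\rho$, inequality $(2.1)$ bounds the measures of the above sets by $C\delta^\eta|\ln\delta|^2$ for $\delta<\frac12$. Part 1 of Lemma 2.5 and $(5.2)$ now give $(1.5b)$.

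\medskip
\noindent{\bf Part 3.} Let $\phi\geq0$ with $\phi(0)>0$. Suppose that $\hat\mu(0,0,0,s)=O(|s|^{-\kappa/2-\tau})$ for some $\tau>\eta$. If $\kappa=3$ this contradicts stationary phase, so let $\kappa\leq2$.

If $\kappa\geq1$, then $\eta\leq\frac23$. For $\Phi=f$, the amplitude in $(5.2)$ is a nonzero constant, depending on the sign of $s$, times $\psi_0$, plus $O(|s|^{-1})$. Here $\psi_0\geq0$ and $\psi_0(0)>0$. If $\kappa=0$, put $\psi_0=\phi$. Whenever $\eta<1$ we may decrease $\tau$ so that $\eta<\tau<1$, and we obtain
\[ \int e^{isf_0}\psi_0=O(|s|^{-\tau})\]
By Lemma 2.2, $|\{|f_0|<\delta\}|\leq C\delta^\tau$ near $0$. This contradicts the definition of $\eta$.

There remains the case $\eta=1$. Then $\kappa=0$ and $f$ vanishes to order exactly three. Since $\tau>1$, the pushforward of $\phi\,dx$ under $f$ has a bounded density, so $|\{|f|<\delta\}|\leq C\delta$ near $0$.

The cubic part of $f$ is odd, so it takes both signs near some point of the shell $1<|x|<2$. The functions $2^{3m}f(2^{-m}x)$ converge to it in $C^1$. For large $m$, they therefore change sign along each segment of a fixed tube in this shell, with bounded derivative and with endpoint values bounded away from $0$. Consequently $\{|f|<\delta\}$ has measure at least $C^{-1}\delta$ in the shell $2^{-m}<|x|<2^{1-m}$, for all large $m$ with $2^{3m}\delta\leq C^{-1}$. Adding over $m$ gives the lower bound $C^{-1}\delta|\ln\delta|$, a contradiction. This completes the proof of Theorem 1.1. \qed

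\section{The proofs of Theorem 1.2 and Corollary 1.3}

If $f$ is not of Varchenko type, then Part 1 of Section 5 proves $(1.6)$ for every $\tau<\beta$, by Corollary 2.6 when $\kappa=0$ and through $(5.2)$ when $\kappa\geq1$. So $f$ is stable.

Suppose $f$ is of Varchenko type. Every Taylor monomial has weight at least $4j$, so $f$ vanishes to order at least four and $\kappa=0$. By Theorem 1.1 and $(4.8)$, $\beta=\frac{2j+1}d$. Consider the deformation
\[ f^t=f+\big((g-t^{2j})^L-g^L\big)h\]
which tends to $f$ in $C^\infty$ as $t\to0$. For small $t>0$, the shell $|g-t^{2j}|\leq t^{2j+1/L}$ has measure comparable to $t^{2j+1+1/L}$. On it $|f-g^Lh|\leq Ct^{d+1}$ and $|h|\leq Ct^b$, so $|f^t|\leq Ct^{d+1}$.

Suppose $(1.6)$ held for all these phases, with $\tau$ as in $(1.7)$. Apply Lemma 2.2 with a fixed nonnegative amplitude equal to $1$ near $0$. It gives $t^{2j+1+1/L}\leq Ct^{(d+1)\tau}$ for all small $t$, which is false. This proves Theorem 1.2.

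Combined with Corollary 2.6, this also shows that $c_0(f)<\eta(f)$ for every $f$ of Varchenko type. Thus the converse of Theorem 3.1 holds for $n=3$.

For Corollary 1.3, restrict the convolution to frequencies $|\lambda|\sim2^m$ by a smooth cutoff. This piece has norm $O(1)$ on $L^1$ and $L^\infty$. By $(1.5a)$ it has norm $O(2^{-m\tau})$ on $L^2$, for any given $\tau<\beta$ if $D$ is small enough. Interpolating and adding over $m$ gives the first assertion. A bound from $L^p$ to $L^p_s$ implies one from $L^2$ to $L^2_s$, by duality and interpolation, and hence implies $(1.5a)$ with $\tau=s$. So the second assertion follows from part 3 of Theorem 1.1. \qed

\section{References}

\parskip=4pt

\noindent[A] V. I. Arnold, {\it Remarks on the stationary phase method and Coxeter numbers}, Russian Math. Surveys {\bf 28} (1973), no. 5, 19--48.

\noindent[BaGuZhZo] S. Basu, S. Guo, R. Zhang, P. Zorin-Kranich, {\it A stationary set method for estimating oscillatory integrals}, J. Eur. Math. Soc. {\bf 28} (2026), 2067--2100.

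\noindent[BNW] J. Bruna, A. Nagel, S. Wainger, {\it Convex hypersurfaces and Fourier transforms}, Ann. of Math. (2) {\bf 127} (1988), 333--365.

\noindent[CaCW] A. Carbery, M. Christ, J. Wright, {\it Multidimensional van der Corput and sublevel set estimates}, J. Amer. Math. Soc. {\bf 12} (1999), 981--1015.

\noindent[Co] T. C. Collins, {\it Log-canonical thresholds in real and complex dimension 2}, arXiv:1707.08994.

\noindent[CLR] G. Comte, J.-M. Lion, J.-P. Rolin, {\it Nature log-analytique du volume des sous-analytiques}, Illinois J. Math. {\bf 44} (2000), 884--888.

\noindent[DK] J.-P. Demailly, J. Koll\'ar, {\it Semi-continuity of complex singularity exponents and K\"ahler--Einstein metrics on Fano orbifolds}, Ann. Sci. \'Ecole Norm. Sup. (4) {\bf 34} (2001), 525--556.

\noindent[DMi] L. van den Dries, C. Miller, {\it Geometric categories and o-minimal structures}, Duke Math. J. {\bf 84} (1996), 497--540.

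\noindent[G1] M. Greenblatt, {\it Fourier decay and $L^p$ Sobolev smoothing for weighted hypersurface measures in $\R^3$}, arXiv:2606.30446.

\noindent[G2] M. Greenblatt, {\it Fourier transforms of indicator functions, lattice point discrepancy, and the stability of integrals}, arXiv:1810.10507.

\noindent[Gr] P. T. Gressman, {\it Uniform estimates for cubic oscillatory integrals}, arXiv:0707.2557.

\noindent[H] L. H\"ormander, {\it The analysis of linear partial differential operators I}, 2nd ed., Springer, Berlin, 1990.

\noindent[IM] I. A. Ikromov, D. M\"uller, {\it Uniform estimates for the Fourier transform of surface-carried measures in $\R^3$ and an application to Fourier restriction}, J. Fourier Anal. Appl. {\bf 17} (2011), 1292--1332.

\noindent[IT] I. A. Ikromov, G. Toshpulatov, {\it Sharp estimates for the Fourier transform of surface-carried measures and maximal operators associated with hypersurfaces in $\R^4$ with vanishing Gaussian curvature}, arXiv:2602.18163.

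\noindent[K1] V. N. Karpushkin, {\it A theorem concerning uniform estimates of oscillatory integrals when the phase is a function of two variables}, J. Soviet Math. {\bf 35} (1986), 2809--2826.

\noindent[K2] V. N. Karpushkin, {\it Uniform estimates of oscillatory integrals with parabolic or hyperbolic phases}, J. Soviet Math. {\bf 33} (1986), 1159--1188.

\noindent[KM] J. Koll\'ar, S. Mori, {\it Birational geometry of algebraic varieties}, Cambridge Tracts in Mathematics 134, Cambridge University Press, 1998.

\noindent[Mi] C. Miller, {\it Expansions of the real field with power functions}, Ann. Pure Appl. Logic {\bf 68} (1994), 79--94.

\noindent[MFK] D. Mumford, J. Fogarty, F. Kirwan, {\it Geometric invariant theory}, 3rd ed., Springer, Berlin, 1994.

\noindent[PSS] D. H. Phong, E. M. Stein, J. A. Sturm, {\it On the growth and stability of real-analytic functions}, Amer. J. Math. {\bf 121} (1999), 519--554.

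\noindent[Sa] M. Saito, {\it On real log canonical thresholds}, arXiv:0707.2308.

\noindent[V] A. N. Varchenko, {\it Newton polyhedra and estimation of oscillating integrals}, Funct. Anal. Appl. {\bf 10} (1976), 175--196.

\end{document}
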